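\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\sing}{sing}

\title{The topology of closed hypersurfaces of low entropy in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every $n\geq 2$, a closed connected hypersurface in $\R^{n+1}$ whose entropy does not exceed that of $\Sp^{n-1}\times\R$ is smoothly isotopic to the round sphere. More generally, for each $1\leq k\leq n-1$ we find topological restrictions on closed hypersurfaces whose entropy does not exceed that of $\Sp^k\times\R^{n-k}$. Each of these thresholds is optimal.
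\end{abstract}

\maketitle

\section{Introduction}
Hypersurfaces in this paper are smooth and properly embedded. The \emph{Gaussian area} and the Colding--Minicozzi \emph{entropy} \cite{CM} of a hypersurface $\Sigma\subset\R^{n+1}$ are
\[
F[\Sigma]=(4\pi)^{-\frac n2}\int_\Sigma e^{-\frac{|x|^2}{4}}\,d\cH^n
\quad\text{and}\quad
\lambda[\Sigma]=\sup_{y\in\R^{n+1},\,\rho>0}F[\rho\Sigma+y].
\]
Write $\lambda_k=\lambda[\Sp^k]=\lambda[\Sp^k\times\R^{n-k}]$. Stone \cite{Stone} showed that
\[
2>\lambda_1>\lambda_2>\cdots\to\sqrt2 .
\]
Our first result is the following.

\begin{thm}\label{MainThm}
Let $n\geq2$. Every closed connected hypersurface $\Sigma\subset\R^{n+1}$ with $\lambda[\Sigma]\leq\lambda[\Sp^{n-1}\times\R]$ is smoothly isotopic to $\Sp^n$.
\end{thm}

Round spheres minimize entropy among closed hypersurfaces. This was proved for self-shrinkers by Colding--Ilmanen--Minicozzi--White \cite{CIMW}, and in general by Bernstein--Wang \cite{BWInvent} and Zhu \cite{Zhu}. Theorem \ref{MainThm} is due to Bernstein--Wang for $n=2$ \cite{BWDuke} and $n=3$ \cite{BWIsotopy}; see also \cite{BWGT}, and the independent proof of Chodosh--Choi--Mantoulidis--Schulze \cite{CCMS1}. Chodosh--Mantoulidis--Schulze \cite{CMS} proved it for $n=4,5$. Building on \cite{CCMS2} and on the surgery of Daniels-Holgate \cite{DH}, they also treated the bound $\lambda[\Sigma]\leq\lambda_{n-2}$ for $n\leq5$.

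For $n\geq 6$ the theorem was known only conditionally. It is proved in \cite{BWIsotopy} under two hypotheses: that no non-flat regular minimal cone of dimension at most $n$, and no non-flat self-shrinker in $\R^n$, has entropy below $\lambda_{n-1}$. The first follows from the Solomon--Yau conjecture, a proof of which appears in the recent preprint \cite{OAI}. The second is the bound of \cite[Conjecture 0.10]{CIMW}, which to our knowledge is open for $n\geq4$. The hypotheses of \cite{CMS} are weaker but of the same kind. We neither assume nor prove any of them.

We deduce Theorem \ref{MainThm} from a result that covers the entropies of all the cylinders. Recall that a map is \emph{$(k+1)$-connected} if it induces isomorphisms on $\pi_j$ for $j\leq k$ and a surjection on $\pi_{k+1}$.

\begin{thm}\label{GeneralThm}
Let $1\leq k\leq n-1$ and let $\Sigma\subset\R^{n+1}$ be a closed connected hypersurface with $\lambda[\Sigma]\leq\lambda_k$. Let $Z$ be either $\Sigma$ or the closure of a component of $\R^{n+1}\setminus\Sigma$. Then there are finite CW complexes $K$ and $L$, with
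\[
\dim K\leq n-k-1,
\]
and maps $Z\to K\to L$ whose composition is $(k+1)$-connected.
\end{thm}

\begin{cor}\label{TopCor}
In the setting of Theorem \ref{GeneralThm} the following is true:
\begin{enumerate}
\item $H_j(Z;\mathcal G)=0$ for $n-k\leq j\leq k$ and every local coefficient system $\mathcal G$;
\item A cup product of classes in $H^*(Z;\mathbb Z)$, each of degree at most $k$, vanishes if its degree is at least $n-k$;
\item $\Sigma$ is not aspherical;
\item If $k=n-2$, then $\pi_1(Z)$ is free and $\pi_j(Z)=0$ for $2\leq j\leq n-2$. If also $n\geq5$, then $\Sigma$ is homeomorphic to $\Sp^n$ or to a connected sum of copies of $\Sp^1\times\Sp^{n-1}$.
\end{enumerate}
\end{cor}

In particular, for any closed connected hypersurface and any $0<j<n$,
\[
H_j(\Sigma;\mathbb Z)\neq0\quad\Longrightarrow\quad\lambda[\Sigma]>\lambda_{\max\{j,\,n-j\}}.
\]
For closed self-shrinkers, Hershkovits--White \cite{HW} proved the bound $\lambda[\Sigma]\geq\lambda_j$. The next statement shows that none of our thresholds can be raised.

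\begin{cor}\label{SharpCor}
Let $r\geq2$ and let $n_1,\dots,n_r$ be positive integers with sum $n$ and maximum $k$. The infimum of the entropies of hypersurfaces in $\R^{n+1}$ diffeomorphic to $\Sp^{n_1}\times\cdots\times\Sp^{n_r}$ equals $\lambda_k$, and it is not attained.
\end{cor}

\begin{rem}
For $k\leq n-2$, Theorem \ref{GeneralThm} is a statement about homotopy types. It falls short of a classification up to isotopy, and we do not show that generic flows have only cylindrical singularities. Likewise, our argument shows in every dimension that the hypersurface in Theorem \ref{MainThm} is a homotopy sphere bounding a contractible domain. For $n\geq 5$ this gives the isotopy, while for $n\leq4$ we quote it from the works above.
\end{rem}

The proofs in \cite{BWIsotopy,CCMS1,CMS} either follow mean curvature flow through its singularities or perturb the singularities away. Both require information on self-shrinkers that is not available in high dimensions. We work instead with the Evans--Spruck regularization \cite{ES} of the level set flow. This is a smooth function $u(x,t)$ for which the graph of $u/\eps$ moves by mean curvature in $\R^{n+2}$.

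By an estimate of Ecker--Huisken \cite{EHAnn}, the curvature of these graphs is dominated by a positive Jacobi field. Our main analytic result, Theorem \ref{AncientThm}, says that a non-flat ancient flow with this property and entropy less than $2$ is convex and has a cylinder as a blowdown. This controls the Hessian of $u$ at those critical points of $u(\cdot,t)$ where $|u_t|\geq\delta$, for any given $\delta>0$ once $\eps$ is small. We know nothing about the remaining critical points. However, if the level is moved at speed $\delta$ in the appropriate direction, they attach no cells in the Morse theory of the time function. The two directions produce $K$ and $L$.

Several ingredients are adapted from earlier work. Blowing up where a curvature ratio is extremal and applying the strong maximum principle is White's method for mean convex flows \cite{WhiteNature,WhiteSub}; see also \cite{HK}. The relation between cylindrical singularities and Morse indices in that setting is also due to White \cite{WhiteTop}. The comparison of a flow with a one-parameter family of disjoint flows is central to \cite{CCMS1,CCMS2,CMS}. Finally, the convexity of asymptotically cylindrical ancient flows is known in far greater generality \cite{CHHW,BL}, but in our situation it has a short direct proof.

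\section{Preliminaries}\label{PrelimSec}

\subsection{Basic notions}
Let $\cM=\{M_t\}$ be a smooth, proper mean curvature flow of hypersurfaces in $\R^{N+1}$, $N\geq2$. We identify $\cM$ with its space-time track, and its entropy is $\sup_t\lambda[M_t]$. Given a unit normal $\nu$, let $A(v,w)=D_vw\cdot\nu$, let $\kappa_1$ be the least eigenvalue of $A$, and let $H=\operatorname{tr}A$. Thus the velocity is $H\nu$. For $X=(x,t)$ put $P(X,r)=B_r(x)\times(t-r^2,t]$.

Write $\Box=\partial_t-\Delta$, with the time derivative taken along normal trajectories and, for tensors, compatibly with the metric. Then $\Box A=|A|^2A$, and so where $A\neq0$,
\begin{equation}\label{NormEqn}
\Box|A|=|A|^3-|A|\,\big|\nabla(A/|A|)\big|^2.
\end{equation}
A \emph{Jacobi field} is a solution of $\Box\phi=|A|^2\phi$. An example is $\nu\cdot e$, for a fixed vector $e$. When we rescale a flow, we rescale Jacobi fields like curvature.

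The Gaussian density ratios
\[
\Theta((x_0,t_0),r)=(4\pi r^2)^{-\frac N2}\int_{M_{t_0-r^2}}e^{-\frac{|x-x_0|^2}{4r^2}}\,d\cH^N
\]
are non-decreasing in $r$ by Huisken's formula \cite{Huisken}. White's regularity theorem \cite{WhiteReg} provides $\eps_0,C>0$, depending only on $N$, with the following property: if $\Theta(X',r')\leq1+\eps_0$ for all $X'\in P(X,r)$ and $r'\leq r$, then $|A|\leq C/r$ on $\cM\cap P(X,r/2)$.

\subsection{Limits of smooth flows}
A point in the support of a Brakke flow is \emph{regular} if the flow is smooth, embedded and of multiplicity one in a space-time neighborhood of it. Otherwise it is \emph{singular}. A \emph{blowdown} of an ancient flow is a limit of the flows $\{\rho_j^{-1}M_{\rho_j^2t}\}_{t<0}$ with $\rho_j\to\infty$. We collect some standard facts.

\begin{prop}\label{LimitProp}
Let $\cM^j$ be smooth flows on $(-\infty,0]$ with entropy at most $\Lambda<2$. A subsequence converges on $\{t<0\}$ to an integral Brakke flow $\cM$, and the following is true:
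\begin{enumerate}
\item The convergence is smooth near regular points of $\cM$. The singular set of $\cM$ is closed and has Hausdorff dimension at most $N-1$ in $\R^{N+1}\times\R$.
\item Each blowdown of $\cM$ has the form $\{\sqrt{-t}\,\Gamma\}_{t<0}$, where $\Gamma$ is an $F$-stationary integral varifold. Moreover, $F[\Gamma]$ is the entropy of $\cM$, and $\dim\sing\Gamma\leq N-2$.
\item If $\spt\Gamma$ contains a self-shrinking hyperplane or round cylinder $\Gamma_0$, then $\Gamma$ is $\Gamma_0$ with multiplicity one.
\end{enumerate}
\end{prop}

\begin{proof}
Compactness is proved in \cite{IlmanenElliptic}. For a limit of smooth flows, points of density one are regular and the convergence near them is smooth \cite{WhiteReg,SW}. White's stratification \cite{WhiteStrat} shows that, off a set of parabolic (hence Euclidean) dimension at most $N-1$, each point has a tangent flow that for $t<0$ is a static cone $C\times\R^{N-2}$. The link of $C$ is a geodesic network. The entropy bound allows only triple junctions, and these do not occur in limits of smooth flows \cite{WhiteCyclic}. So $C$ is a plane of multiplicity one and the point is regular. This gives (1).

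The description of blowdowns follows from the monotonicity formula as in \cite{IlmanenSing}, because $\lim_{r\to\infty}\Theta(X,r)$ does not depend on $X$. A blowdown is again a limit of smooth flows, so (1) bounds $\dim\sing\Gamma$.

In (3), the difference $\Gamma-\Gamma_0$ is an $F$-stationary integral varifold with Gaussian area less than $1$. It therefore vanishes, by monotonicity.
\end{proof}

\subsection{Lowering the entropy}

\begin{lem}\label{StrictLem}
Let $1\leq k\leq n-1$. A closed connected hypersurface $\Sigma\subset\R^{n+1}$ with $\lambda[\Sigma]\leq\lambda_k$ is isotopic to one with entropy less than $\lambda_k$.
\end{lem}

\begin{proof}
The entropy of a closed hypersurface is attained \cite[Lemma 7.7]{CM}. So flowing for a short time strictly lowers it, unless $\Sigma$ is a self-shrinker up to translation and dilation. A closed self-shrinker is either round, with entropy $\lambda_n<\lambda_k$, or has arbitrarily small normal graphs of lower entropy \cite[Theorem 0.12]{CM}.
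\end{proof}

\section{Ancient flows with a dominating Jacobi field}\label{AncientSec}
This section is devoted to the following result.

\begin{thm}\label{AncientThm}
Let $\cM=\{M_t\}_{t\leq0}$ be a smooth, non-flat flow of connected hypersurfaces in $\R^{N+1}$ with entropy less than $2$. Suppose there is a positive Jacobi field $\phi$ with $|A|\leq\phi$. Then the following is true:
\begin{enumerate}
\item For some $1\leq m\leq N$, one blowdown of $\cM$ is a shrinking $\Sp^m\times\R^{N-m}$ of multiplicity one. In particular, the entropy of $\cM$ is $\lambda_m$.
\item For a suitable choice of unit normal, $A\geq0$ on $\cM$.
\item If $\nu\cdot e>0$ on $\cM$ for some fixed vector $e$, then $A$ has rank at least $m+1$ everywhere.
\end{enumerate}
\end{thm}

Multiplying $\phi$ by a constant, we assume throughout that $\sup_\cM|A|/\phi=1$. Constants may depend on $\cM$ and $\phi$. We first show that $\phi$ controls the regularity scale.

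\begin{lem}\label{ScaleLem}
There are constants $c,C_i>0$ so that, for all $X\in\cM$ and $i\geq0$,
\[
|\nabla^iA|\leq C_i\,\phi(X)^{i+1}\quad\text{on }\cM\cap P(X,c/\phi(X)).
\]
\end{lem}

\begin{proof}
Let $r(X)$ be the supremum of those $r$ for which $|A|\leq1/r$ on $\cM\cap P(X,r)$. By the interior estimates of \cite{EHInvent}, it is enough to bound $r\phi$ from below.

Suppose that $r(X_j)\phi(X_j)\to0$. Translate $X_j$ to the space-time origin $O$ and rescale. This gives flows $\cM^j$ with Jacobi fields $\phi_j\geq|A|$, for which $r(O)=1$ and $\phi_j(O)\to0$. Pass to a limit $\cM^\infty$ as in Proposition \ref{LimitProp}, and let $S$ be its singular set.

In a backward neighborhood of $O$ the convergence is smooth, and it has multiplicity one by the entropy bound. The parabolic Harnack inequality gives $\phi_j\to0$ locally uniformly in the part of this neighborhood where $t<0$. Hence $\cM^\infty$ is there a static hyperplane $\Pi$ through the origin.

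Let $G$ be the set of points of $\Pi\times(-\infty,0)$ near which $\cM^\infty$ is the static hyperplane $\Pi$ and $\phi_j\to0$ uniformly. It is relatively open and contains points with times arbitrarily close to $0$. We claim that it contains every $X\in(\Pi\times(-\infty,0))\setminus S$.

As $\cH^N(S)=0$, almost every line through $X$ in $\Pi\times\R$ misses $S$. So some segment that avoids $S$ runs from a point of $G$ to $X$, with time strictly decreasing. Suppose $X'$ is the first point of the segment outside $G$. It lies in the support of $\cM^\infty$ and not in $S$, so the convergence is smooth near it. Apply the Harnack inequality from a slightly later point of the segment. It gives $\phi_j\to0$, and hence $A=0$, in a full neighborhood of $X'$ in $\cM^\infty$. Thus $X'\in G$, a contradiction which proves the claim.

It follows that each time slice of $\cM^\infty$ contains $\Pi$. By Proposition \ref{LimitProp}(2) and (3), $\cM^\infty$ has entropy $1$. Fix a large $R$. Using monotonicity and the convergence at time $-2R^2$, we find that for large $j$ the density ratios of $\cM^j$ with centers in $P(O,R)$ and scales at most $R$ are below $1+\eps_0$. So $|A|\leq C/R$ on $\cM^j\cap P(O,R/2)$, which contradicts $r(O)=1$.
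\end{proof}

The next lemma is a localized maximum principle. It says that a positive value of a curvature ratio is nearly matched at every large scale, at a point where $\phi$ is comparable to the inverse of that scale.

\begin{lem}\label{MaxLem}
Let $\psi$ be either $|A|$ or $-\kappa_1$. For each $\alpha>0$ there is a $\beta\geq1$ with the following property. Suppose that $X_0=(x_0,t_0)\in\cM$ satisfies $\frac\psi\phi(X_0)\geq2\alpha$, that $0<\eta\leq\alpha$, and that $D\geq2\beta/\phi(X_0)$. On $\{t\leq t_0\}$ define
\[
d(x,t)=\big(|x-x_0|^2+t_0-t+D^2\big)^{1/2}.
\]
Then there is a point $Y\in\cM\cap\{t\leq t_0\}$ with
\[
\frac\psi\phi(Y)\geq\frac\psi\phi(X_0)-\eta,\qquad D\leq d(Y)\leq\frac{2D}\eta,\qquad d(Y)\phi(Y)=2\beta.
\]
\end{lem}

\begin{proof}
Fix $\beta\geq 1$ with $\beta\alpha^2>N+3+2C_1/\alpha$, and let $\theta=\eta/D$. Consider
\[
Q=\frac\psi\phi-\theta\Big(d-\frac\beta\phi\Big)\quad\text{on}\quad E=\cM\cap\{t\leq t_0,\ d\phi\geq2\beta\}.
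\]
The set $E$ is closed and contains $X_0$, and on it $Q\leq\psi/\phi-\theta d/2\leq1-\theta d/2$. So $Q$ attains its maximum $q$ at some $Y\in E$, and
\[
\frac\psi\phi(Y)\geq q\geq Q(X_0)\geq\frac\psi\phi(X_0)-\eta\geq\alpha,\qquad \theta d(Y)\leq2.
\]
It remains to rule out $d(Y)\phi(Y)>2\beta$, so suppose this holds.

There is a smooth function $\tilde\psi\leq\psi$ near $Y$ that satisfies, at $Y$,
\[
\tilde\psi=\psi,\qquad|\nabla\tilde\psi|\leq|\nabla A|,\qquad\Box\tilde\psi\leq|A|^2\tilde\psi.
\]
If $\psi=|A|$, take $\tilde\psi=\psi$ and use \eqref{NormEqn}. If $\psi=-\kappa_1$, take $\tilde\psi=-A(w,w)$, where $w$ is a unit eigenvector for $\kappa_1$ at $Y$, extended by parallel transport along radial geodesics and in time. The function
\[
G=\tilde\psi+\theta\beta-(q+\theta d)\phi
\]
is at most $\phi(Q-q)\leq0$ in a backward neighborhood of $Y$, and it vanishes at $Y$. Thus $\nabla G=0$ and $\Box G\geq0$ at $Y$.

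We have $|\nabla d|\leq1$ and $\Box d^2=-2N-1$, so $\Box d\geq-(N+1)/d$. Also $1/d\leq\phi$ on $E$. The equation $\nabla G=0$ reads $(q+\theta d)\nabla\phi=\nabla\tilde\psi-\theta\phi\nabla d$. Hence Lemma \ref{ScaleLem} gives
\[
|\nabla\phi|\leq\frac{C_1\phi^2}\alpha+\frac\phi d\leq\Big(\frac{C_1}\alpha+1\Big)\phi^2
\]
at $Y$. Since $|A|\geq\psi\geq\alpha\phi$ there,
\begin{align*}
0\leq\Box G&\leq|A|^2(G-\theta\beta)-\theta\phi\,\Box d+2\theta\,\nabla d\cdot\nabla\phi\\
&\leq\theta\phi^2\Big(-\beta\alpha^2+N+3+\frac{2C_1}\alpha\Big)<0.
\end{align*}
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{AncientThm}]
(1) Choose $X_j=(x_j,t_j)\in\cM$ with $\frac12\leq\frac{|A|}\phi(X_j)\to1$. Apply Lemma \ref{MaxLem} at $X_j$ with $\psi=|A|$, $\alpha=\frac14$, $\eta_j\to0$ and
\[
D_j\geq\max\big\{2\beta/\phi(X_j),\ j(1+|x_j|+|t_j|^{1/2})\big\}.
\]
Let $Y_j$ be the resulting points and put $\rho_j=d(Y_j)\to\infty$. Rescale $\cM$ by $\rho_j^{-1}$ about the space-time origin. Along a subsequence, the rescaled flows converge to a blowdown $\{\sqrt{-t}\,\Gamma\}$, and the rescaled points $Y_j'$ converge to a point $Y$ with $t(Y)\leq0$. The rescaled Jacobi fields $\phi_j$ satisfy $\phi_j(Y'_j)=2\beta$, and $|A|(Y_j')\to2\beta$.

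By Lemma \ref{ScaleLem}, the flows converge smoothly on small backward neighborhoods of $Y_j'$ of a fixed size, on which we may assume $|A|\geq\beta$. On these neighborhoods $f_j=\phi_j-|A|$ is non-negative, $f_j(Y_j')\to0$ and, by \eqref{NormEqn},
\[
\Box f_j\geq g_j:=|A|\,\big|\nabla(A/|A|)\big|^2.
\]
Parametrize the neighborhoods over a fixed parabolic cylinder, and let $v_j$ solve $\Box v_j=g_j$ with zero data on the parabolic boundary. Then $0\leq v_j\leq f_j$. In the limit we obtain $v\geq0$ with $\Box v=\lim g_j\geq0$ and $v(Y)=0$. By the strong maximum principle $v$ vanishes identically, and hence so does $\lim g_j$. Therefore the regular part of $\Gamma$ contains a connected open set $U$ on which $A\neq0$ and $A/|A|$ is parallel.

On $U$ the kernel of $A$ is parallel, so it is a fixed linear subspace of $\R^{N+1}$. Let $m$ be the rank of $A$.

Suppose $m\geq2$. Put $\omega=\nabla\log|A|$, so that $\nabla_iA_{jl}=\omega_iA_{jl}$. In an eigenbasis the Codazzi equations give $\omega_iA_{jj}=0$ for $i\neq j$. Thus $\omega=0$ and $A$ is parallel. By the Gauss equation $A$ then has only one non-zero eigenvalue, so $U$ is a piece of a round cylinder. The self-shrinker equation forces this to be $\Gamma_0=\Sp^m_{\sqrt{2m}}\times\R^{N-m}$, up to rotation.

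Suppose $m=1$. After shrinking $U$, it is a piece of $\Gamma_0=\gamma\times\R^{N-1}$, where $\gamma$ is a complete, non-straight, immersed self-shrinking curve. Such a curve is either the round circle or has a transverse self-intersection \cite{AL,Hall}.

In both cases $\Gamma_0$ is a connected, real analytic, immersed hypersurface. As $\dim\sing\Gamma\leq N-2$, removing the points that lie over $\sing\Gamma$ leaves it connected. The regular part of $\Gamma$ is also real analytic, so analytic continuation from $U$ gives $\Gamma_0\subset\spt\Gamma$. A transverse self-intersection of $\gamma$ would put an $(N-1)$-plane in $\sing\Gamma$. Hence $\Gamma_0$ is always a round cylinder, and $\Gamma=\Gamma_0$ by Proposition \ref{LimitProp}(3).

(2) The flows rescaled by $\rho_j^{-1}$ converge smoothly on $\{t<0\}$ to the shrinking cylinder, which is connected. After passing to a subsequence, we may choose $\nu$ on $\cM$ so that $A\geq0$ in the limit.

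Suppose $\kappa_1(X_0)<0$ at some point. Apply Lemma \ref{MaxLem} at $X_0$ with $\psi=-\kappa_1$, $\eta=\alpha=\frac12\frac\psi\phi(X_0)$ and $D=\rho_j$. After rescaling we get a bounded sequence of points $Y_j'$ with
\[
\beta\alpha\leq\phi_j(Y_j')\leq2\beta\quad\text{and}\quad\kappa_1(Y_j')\leq-\beta\alpha^2.
\]
By Lemma \ref{ScaleLem}, $\kappa_1\leq-\beta\alpha^2/2$ on backward neighborhoods of $Y_j'$ of a fixed size. So the shrinking cylinder has $\kappa_1<0$ somewhere at a negative time, which is absurd.

(3) We apply Hamilton's strong maximum principle \cite[Lemma 8.2]{Hamilton} (cf.\ \cite{WhiteNature}) to the semidefinite tensor $A$. It shows that the rank of $A$ at any point is at least its rank at all points of earlier times. So for all sufficiently negative $t$ the rank equals its minimum $\ell$ over $\cM$. At those times the kernel is parallel in space and time, and $M_t$ is invariant under translations along a fixed subspace $V$ of dimension $N-\ell$.

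Hence $V$ lies in the axis of the cylinder $\Gamma$. So does $e$, because $\nu\cdot e\geq0$ on $\Gamma$, whereas $\nu\cdot e$ is odd under $x\mapsto-x$. Since $\nu\cdot e>0$ on $\cM$, we have $e\notin V$. Therefore $N-m\geq N-\ell+1$.
\end{proof}

\section{The regularized level set flow}\label{GraphSec}
Let $\Sigma\subset\R^{n+1}$ be a closed connected hypersurface with $\lambda[\Sigma]<\lambda_k$, where $1\leq k\leq n-1$. Let $d_\Sigma$ be its signed distance function, positive outside, and let $\Sigma_s=\{d_\Sigma=s\}$. Entropy is continuous under smooth convergence of closed hypersurfaces. So we may fix $a>0$ and $\Lambda<\lambda_k$ such that $d_\Sigma$ is smooth on $\{|d_\Sigma|<4a\}$ and $\lambda[\Sigma_s]\leq\Lambda$ for $|s|\leq a$.

Let $\zeta$ be a smooth odd function that is the identity on $[-2a,2a]$, strictly increasing on $[-3a,3a]$ and constant on $[3a,\infty)$. Put $u_0=\zeta\circ d_\Sigma$. Fix $R$ with $\{d_\Sigma\leq4a\}\subset B_R$, and put $T=R^2$. Below, $D$ denotes derivatives in $x\in\R^{n+1}$.

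\begin{prop}\label{GraphProp}
For every $\delta>0$ there is a smooth function $u$ on $\R^{n+1}\times[0,T]$, with $u(\cdot,0)=u_0$, so that the following is true:
\begin{enumerate}
\item The set $\{u\leq a\}$ is compact and does not meet $\{t=T\}$;
\item If $\sigma\in\{1,-1\}$, and at some point $|u|\leq a$, $Du=0$ and $\sigma u_t\geq\delta$, then $\sigma D^2u$ has at least $k+2$ positive eigenvalues at that point.
\end{enumerate}
\end{prop}

\begin{proof}
Put $N=n+1$. Write points of $\R^{N+1}$ as $(x,z)$, and let $e$ be the unit vector in the $z$-direction. For $\eps>0$ the function $u_0/\eps$ has bounded derivatives of all orders. By \cite[Section 4]{EHAnn}, its graph has a smooth evolution $M_t$ by entire graphs for all $t\geq0$, along which $\sup|A|/(\nu\cdot e)$ does not increase. Here $\nu$ is the upward normal. Define $u$ by requiring that $M_t$ be the graph of $u(\cdot,t)/\eps$. We show that $u$ has the required properties when $\eps$ is small.

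\emph{Step 1: Uniform estimates.} In graph coordinates $A_{ij}=\eps^{-1}(\nu\cdot e)D_{ij}u$, and the induced metric dominates the Euclidean one. So, with $C_*=\sup|D^2u_0|$,
\begin{equation}\label{DomEqn}
|A|\leq C_*\,\eps^{-1}\,\nu\cdot e
\end{equation}
holds at $t=0$, and hence at all times.

The area element of $M_0$ is at most $1+|Du_0|/\eps$, and all but two of the non-empty level sets of $u_0$ are hypersurfaces $\Sigma_s$ with $|s|<3a$. By the coarea formula,
\begin{equation}\label{AreaEqn}
\cH^N(M_0\cap B_r(p))\leq Cr^N\quad\text{for all $p$ and $r$},
\end{equation}
with $C$ independent of $\eps$. By monotonicity, the $M_t$ have uniformly bounded area ratios as well. Finally, comparison with shrinking spheres shows that each point of $M_t$ is within distance $\sqrt{2Nt}$ of $M_0$.

\emph{Step 2: Proof of (1).} Let $R'=R+\sqrt{2NT}$. On $M_0\cap\{|z|\leq2a/\eps\}$ we have $|x|\leq R$. So, for small $\eps$ and $t\leq T$, we have $|x|\leq R'$ on $M_t\cap\{|z|\leq\frac{3a}{2\eps}\}$. By continuity in $t$, it follows that $u>a$ wherever $|x|>R'$.

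Suppose $(x_0,z_0)\in M_T$ and $|z_0|\leq a/\eps$. The function
\[
g=|x|^2-\tfrac12(z-z_0)^2+(2n-1)t
\]
satisfies $\Box g\leq0$, since $\Box|x|^2\leq-2n$ and $\Box(z-z_0)^2\geq-2$. Let $h^2=2(R'^2+2nT)$, and take $\eps$ so small that $h\leq a/(2\eps)$. The part of the flow where $|z-z_0|\leq h$ and $t\leq T$ is compact. On it, $g\leq R^2$ when $t=0$, and $g\leq0$ when $|z-z_0|=h$. The maximum principle gives $(2n-1)T\leq R^2$, which is false. So $|u(\cdot,T)|>a$ everywhere, and $u(\cdot,T)>a$ by connectedness.

\emph{Step 3: Small times.} We claim there is a $t_*>0$, independent of small $\eps$, so that $Du\neq0$ on $\{|u|\leq a,\ t\leq t_*\}$. Where $|z|\leq2a/\eps$, the slice of $M_0$ at height $z$ is $\Sigma_{\eps z}$. So this part of $M_0$ has nearly horizontal normal and has curvature bounded independently of $\eps$.

The pseudolocality theorem \cite[Theorem 1.5]{INS} applies to smooth flows with bounded area ratios. It says that if the initial hypersurface is a graph of sufficiently small slope near a point, at a given scale, then the flow remains a graph of slope less than $1$ over the same plane, in a definite neighborhood of the point and for a definite time. As $M_t$ lies within $\sqrt{2Nt}$ of $M_0$, we conclude that $\nu\neq e$ on $M_t\cap\{|z|\leq a/\eps\}$ for $t\leq t_*$. This is the claim.

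\emph{Step 4: Proof of (2).} Suppose (2) fails for a sequence $\eps_j\to0$, at points $(x_j,t_j)$ and with a fixed sign $\sigma$. Let $u^j$ and $M^j_t$ be the corresponding functions and graphs, and put $s_j=u^j(x_j,t_j)$ and $p_j=(x_j,s_j/\eps_j)$. By Steps 2 and 3 we may assume that $x_j\to\bar x$, $s_j\to s\in[-a,a]$ and $t_j\to\bar t\geq t_*$. Consider the flows
\[
\tilde M^j_\tau=\eps_j^{-1}\big(M^j_{t_j+\eps_j^2\tau}-p_j\big),\qquad-t_j\eps_j^{-2}\leq\tau\leq0.
\]
By \eqref{DomEqn} they satisfy $|A|\leq C_*\,\nu\cdot e\leq C_*$. At the space-time origin,
\[
\nu=e,\qquad A=D^2u^j(x_j,t_j),\qquad H=u^j_t(x_j,t_j).
\]
So a subsequence converges smoothly, in the pointed sense, to an ancient flow $\tilde\cM$ of complete connected immersed hypersurfaces with $|A|\leq C_*\,\nu\cdot e$. At the origin $\sigma H\geq\delta$, so $\tilde\cM$ is not flat.

We check that $\nu\cdot e>0$ on $\tilde\cM$. Since $|\nabla(\nu\cdot e)|\leq C_*\,\nu\cdot e$, if $\nu\cdot e$ vanished at one point it would vanish on the whole time slice. By the maximum principle it would then vanish at all later times. But it equals $1$ at the origin.

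Next we bound the entropy. Fix $(y,\tau)$ and $r>0$ with $\tau-r^2\leq0$. By monotonicity, the ratio $\Theta((y,\tau),r)$ of $\tilde M^j$ is at most the ratio of $M^j$ centered at $(p_j+\eps_jy,\,t_j+\eps_j^2\tau)$ and computed on the initial slice $M^j_0$. The translates $M^j_0-(0,s_j/\eps_j)$ converge locally smoothly to $\Sigma_s\times\R$. In view of \eqref{AreaEqn}, the latter ratios converge to
\[
F\big[\bar t^{-1/2}(\Sigma_s-\bar x)\big]\leq\lambda[\Sigma_s]\leq\Lambda.
\]
Hence $\tilde\cM$ has entropy at most $\Lambda<2$. As its curvature is bounded, this also shows that it is properly embedded.

Thus Theorem \ref{AncientThm} applies with $\phi=C_*\,\nu\cdot e$. From $\lambda_m\leq\Lambda<\lambda_k$ we get $m\geq k+1$. So at the origin $A$ is semidefinite of rank at least $k+2$, and its sign is that of $H$. Hence $\sigma D^2u^j(x_j,t_j)$ has at least $k+2$ positive eigenvalues for large $j$, contrary to our assumption.
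\end{proof}

\section{Concluding the proof}\label{FinalSec}
We use the following form of Morse theory on manifolds with boundary \cite{Braess,Laudenbach}. Let $W$ be a compact manifold with corners whose boundary consists of a bottom, a top and a lateral part. Let $f$ be a function with $df\neq0$ on $W$. Assume that the bottom and top, if non-empty, are the extreme level sets of $f$, and that $f$ restricts to a Morse function on the lateral boundary with no critical points on the corners. Call a critical point of this restriction \emph{inward} if $f$ increases in the inward normal direction there. Then, up to homotopy, $W$ is obtained from its bottom by attaching one cell for each inward critical point, of dimension equal to the Morse index.

\begin{proof}[Proof of Theorem \ref{GeneralThm}]
By Lemma \ref{StrictLem} and isotopy extension, we may assume $\lambda[\Sigma]<\lambda_k$. Take $a$ and $T$ as in Section \ref{GraphSec}, put $\delta=a/(4T)$, and let $u$ be given by Proposition \ref{GraphProp}.

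Let $v=|u|$ if $Z=\Sigma$, let $v=u$ if $Z$ is the bounded side, and let $v=-u$ if $Z$ is the unbounded side. Fix a closed ball $B\subset\R^{n+1}$ whose interior contains the projection of $\{u\leq a\}$. By Sard's theorem, choose $b\in(0,a/4)$ to be a regular value of both $\pm u-\delta t$, and $c\in(3a/4,a)$ to be a regular value of both $\pm u+\delta t$. Inside $B\times[0,T]$ define
\[
K=\{v\leq b+\delta t\}\quad\subset\quad L=\{v\leq c-\delta t\}.
\]
The inclusion holds because $b+\delta t<a/2<c-\delta t$.

Both sets are compact manifolds with corners. Their lateral boundaries lie in $\{0<|u|<a\}$, apart from the component $\partial B\times[0,T]$ in the unbounded case, on which $t$ has no critical points. The slices $K_0\subset L_0$ at $t=0$ both deformation retract to $Z\cap B$, which is a deformation retract of $Z$. The slice $K_T$ is empty or equal to $B$. The critical points of $t$ on the lateral boundaries are the points where $Du=0$, and they form a compact subset of $\{0<t<T\}$.

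Consider $f=t$ on $L$. Near a critical point, $L=\{\sigma u+\delta t\leq c\}$ for some $\sigma\in\{1,-1\}$. The point is inward exactly when $\sigma u_t+\delta<0$. In that case the Hessian of $f$ along the boundary is
\[
\frac{\sigma D^2u}{|\sigma u_t+\delta|},
\]
and by Proposition \ref{GraphProp}(2) it has at least $k+2$ negative eigenvalues.

Now consider $f=-t$ on $K$. Near a critical point, $K=\{\sigma u-\delta t\leq b\}$. The point is inward exactly when $\sigma u_t-\delta>0$. In that case the Hessian of $f$ along the boundary is
\[
\frac{\sigma D^2u}{\sigma u_t-\delta},
\]
and it has at least $k+2$ positive eigenvalues.

In both cases, perturb $f$ slightly in $C^2$ near the critical set so that it becomes Morse on the lateral boundary. By compactness, each new inward critical point is close to an old inward one, so the eigenvalue counts persist.

It follows that $L$ is obtained from $L_0$ by attaching finitely many cells of dimension at least $k+2$. Hence $L_0\to L$ is $(k+1)$-connected. Likewise, $K$ is obtained from $K_T$, which is empty or contractible, by attaching finitely many cells of dimension at most $(n+1)-(k+2)=n-k-1$. The maps $Z\simeq K_0\to K\to L$ therefore have the required properties, once $K$ and $L$ are replaced by homotopy equivalent CW complexes.
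\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm}]
Apply Theorem \ref{GeneralThm} with $k=n-1$. Then $K$ is a finite set, so $Z\to L$ is null-homotopic and $\pi_j(Z)=0$ for $j\leq n-1$. Thus $\Sigma$ is a homotopy sphere and the compact domain $\Omega$ that it bounds is $(n-1)$-connected. By Alexander duality $H_j(\Omega)=0$ for $j\geq n$, so $\Omega$ is contractible.

Let $n\geq5$. A compact contractible smooth manifold of dimension at least $6$ with simply connected boundary is diffeomorphic to a ball \cite[\S9]{Milnor}. By the disc theorem \cite{Palais}, $\Omega$ is then ambiently isotopic to a round ball. For $n=2,3,4$ the statement is, respectively, \cite[Corollary 1.3]{BWDuke} together with Alexander's theorem \cite{Alexander}, \cite[Theorem 1.1]{BWIsotopy}, and \cite[Corollary 1.5(a)]{CMS}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{TopCor}]
As $k\geq1$, the map $Z\to L$ is an isomorphism on $\pi_1$, so local systems on $Z$ come from $L$. The map induces isomorphisms on homology and cohomology in degrees at most $k$. Since it factors through $K$, it induces zero in degrees at least $n-k$. This proves (1) and (2).

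If $\Sigma$ were aspherical, the map $\Sigma\to L$ would have a left homotopy inverse. The identity of $\Sigma$ would then factor through $K$ up to homotopy, contradicting $H_n(\Sigma)\neq0$. This proves (3).

If $k=n-2$, then $K$ is a graph and $\pi_j(Z)$ injects into $\pi_j(K)$ for $j\leq n-2$. This gives the first part of (4). The second follows from \cite[Theorem 1.3]{GS}: a closed orientable smooth $n$-manifold, $n\geq5$, with $\pi_1$ free of rank $g$ and $\pi_j=0$ for $2\leq j\leq n/2$, is homeomorphic to the connected sum of $g$ copies of $\Sp^1\times\Sp^{n-1}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{SharpCor}]
The top cohomology class of the product is a cup product of classes of degree at most $k$, and $k\leq n-1$. So, by Corollary \ref{TopCor}(2), each such hypersurface has entropy greater than $\lambda_k$.

Conversely, let $V$ be the product with one factor $\Sp^k$ omitted. By taking tubes repeatedly, $V$ embeds as a hypersurface of $\R^{n-k+1}$, and hence in $\R^{n+1}$ with trivial normal bundle. For small $\eps$, the set $V_\eps$ of points at distance $\eps$ from $V$ is diffeomorphic to $V\times\Sp^k$, and
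\[
\cH^n(V_\eps\cap B_\rho(x))\leq C\min\{\rho^n,\ \eps^k\rho^{n-k}\}\quad\text{for all $x$ and $\rho$}.
\]
Take any $\eps_j\to0$, any points $y_j$ and any scales $\rho_j>0$. If $\rho_j/\eps_j\to\infty$, this bound gives $F[\rho_j^{-1}(V_{\eps_j}-y_j)]\to0$. If $\rho_j/\eps_j$ is bounded, a subsequence of $\rho_j^{-1}(V_{\eps_j}-y_j)$ converges smoothly to a round $\Sp^k\times\R^{n-k}$, a hyperplane or the empty set, and the Gaussian areas converge. Hence $\limsup_{\eps\to0}\lambda[V_\eps]\leq\lambda_k$.
\end{proof}

\end{document}
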